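\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem*{thrm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{defns}[thm]{Definitions}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Aside}
\newtheorem{eg}[thm]{Example}

\newcommand{\sh}[1]{\mathcal{#1}}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\divg}{div}

\title{Affine manifolds are rigid analytic spaces\\ over any non-Archimedean field}
\author{Claude}
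\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Macpherson identified affine manifolds with the boundaryless, overconvergent rigid analytic spaces over $\F_1(\!(t)\!)$. I prove that, for compact manifolds, such an identification holds over an arbitrary non-Archimedean field $k$. Compact $k$-affine manifolds form a full subcategory of the proper $k$-analytic spaces, whose objects are exactly the spaces admitting an affinoid torus fibration. Toric boundary is allowed.

In residue characteristic zero, the correspondence on objects and isomorphisms extends to affine manifolds with standard singularities, in every dimension. For these, the lifting problem of Kontsevich and Soibelman has one and only one locally standard solution. No polarisation or scattering diagram is used.
\end{abstract}

\tableofcontents

\section{Introduction}

An affine manifold with integral monodromy is a recipe for glueing domains in an algebraic torus by monomial maps. The recipe goes back to the uniformisations of Tate and Mumford, and Kontsevich and Soibelman \cite{KS} made it the basis of a non-Archimedean approach to mirror symmetry. Macpherson \cite{Mac1,Mac2} showed that it accounts for everything in a geometry without addition: $\Z$-affine manifolds are equivalent to the boundaryless, overconvergent rigid analytic spaces locally of finite type over $\F_1(\!(t)\!)$. By base change to a non-Archimedean field $k$, he then obtained a $k$-analytic space fibred over the manifold.

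His theorem says nothing about the fullness or the image of this base change. Over $k$, each chart has an infinite-dimensional group of automorphisms $z\mapsto z(1+g)$, which can be used both to glue new spaces and to define new maps. The purpose of this paper is to show that over a compact base they contribute nothing, so that the equivalence holds over $k$ itself. We also remove two restrictions of \cite{Mac2}: the manifolds may have boundary or, in residue characteristic zero, singularities.

\subsection*{Torus fibrations}

A \emph{$k$-affine manifold} is a manifold with an atlas whose transition maps are lifted to $\mathrm{GL}_n(\Z)\ltimes(k^\times)^n$ \cite[\S7]{KS}. Replacing $k^\times$ with $t^\Z$ gives the $\Z$-affine manifolds of \cite{Mac2}. We allow a boundary at infinity, modelled on tropical toric varieties (def.~\ref{DEF_AFF}). Such a manifold $B$ determines an analytic space $X_B$ with a boundary divisor and a map to $B$.

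A \emph{torus fibration} is a pair $(X,\partial X)$ with a map $X\to B$ that has this form locally on $B$. Its transition maps are arbitrary analytic isomorphisms. When $\partial X=\emptyset$, it is an affinoid torus fibration in the usual sense. An analytic morphism is \emph{non-boundary} if it carries $X\setminus\partial X$ into $X'\setminus\partial X'$; it is not asked to respect any fibration.

\begin{thrm}[\ref{MAIN}]
Let $k$ be any complete, non-trivially valued non-Archimedean field. The functor $B\mapsto X_B$ is an equivalence
\[
\left\{\begin{matrix}\text{compact $k$-affine manifolds}\\ \text{with boundary}\end{matrix}\right\}
\ \tilde\longrightarrow\
\left\{\begin{matrix}\text{compact pairs $(X,\partial X)$ admitting a torus}\\ \text{fibration, with all non-boundary morphisms}\end{matrix}\right\}.
\]
The same holds for complete boundaryless bases in place of compact ones.
\end{thrm}

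Thus a proper affinoid torus fibration has a unique maximal monomial atlas, and every analytic map between two such spaces is monomial. Some hypothesis on the base is necessary (e.g.~\ref{SHARP}). The proof does not need compact bases to be complete, so it is independent of the Markus conjecture.

\subsection*{Singularities}

Extending the correspondence to singular affine manifolds is raised as a further problem in \cite[\S1]{Mac2}. Our \emph{standard singularities} (def.~\ref{DEF_SING}) are modelled on products of a torus with hypersurfaces
\[ x_0x_1\cdots x_p=1+z_1+\cdots+z_q. \]
In dimension two this is the focus-focus singularity. In dimension three the models have the monodromy of the edges, positive vertices and negative vertices of \cite{CBM}, and in general that of the simple singularities of \cite{GS1} whose monodromy simplices are unimodular.

\begin{thrm}[\ref{SING}]
Let $k$ have residue characteristic zero. In every dimension, there is an equivalence of groupoids
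\[
\left\{\begin{matrix}\text{torus fibrations with standard}\\ \text{singularities over a compact base}\end{matrix}\right\}
\ \tilde\longrightarrow\
\left\{\begin{matrix}\text{compact $k$-affine manifolds}\\ \text{with standard singularities}\end{matrix}\right\}.
\]
\end{thrm}

In particular, each object on the right is the base of a canonical smooth, proper analytic space, with a volume form defined up to sign. The shape of the discriminant is part of the local model (\S\ref{STD}). I do not treat other singularities, and I do not know a version of this second theorem in positive residue characteristic.

\subsection*{The lifting problem}

Recovering an analytic space from a singular $k$-affine manifold is the \emph{lifting problem} of \cite[\S7]{KS}. Kontsevich and Soibelman expect, under mild conditions on the singularities, a solution that is unique once the periods are fixed. They prove existence for K3 surfaces, using an auxiliary infinite collection of lines, and conjecture that the result does not depend on the lines. That conjecture is corollary \ref{LINES}.

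In higher dimensions, Gross and Siebert \cite{GS2} construct formal degenerations from an integral polyhedral decomposition and a polarisation, and Ruddat and Siebert \cite{RS} compute the periods of these families and prove their versality. Smoothings of a given degenerate fibre are obtained without scattering in \cite{CLM,FFR}. Here no central fibre is given, the valuation need not be discrete, and uniqueness holds among all locally standard fibrations. Karwa and Lai \cite{KL} show, by way of the Torelli theorem for Looijenga pairs, that the $k$-affine structure determines a log Calabi-Yau surface. Toric co-ordinates along individual strata of a model are found in \cite{NXY,MPS}.

\subsection{On the method}

Both theorems reduce to the vanishing of the cohomology of a sheaf of small co-ordinate changes. A non-constant monomial is the exponential of an affine function without critical points. Hence, when we filter the sheaf by norm and move the cut-off slowly, the cohomology never changes (\S\ref{NORM}). This is a form of the non-characteristic deformation argument of \cite[\S2.7]{KaSch}. For the structure sheaf of a smooth fibration, such a vanishing is also what homological mirror symmetry \cite{Ab} leads one to expect. In the singular case (\S\ref{LOCAL}) the main work is to split the divergence-free vector fields into pieces, each of which extends and decays in some direction of the base.

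\paragraph{Conventions} Analytic spaces are those of Berkovich. Ours have no Berkovich boundary, so they may equally be read as overconvergent rigid spaces. Bases are Hausdorff and second countable. Given a fibration $\pi:X\to B$, I write $\sh O=\pi_*\sh O_X$, and $|g|_b$ for the supremum of $|g|$ on $\pi^{-1}b$. The maximal ideal of the valuation ring $\sh O_k$ is $\lie m$.

\section{Remarks on normed sheaves}\label{NORM}

\subsection{Subsheaves of a constant sheaf}

Let $E$ be a subsheaf of a constant sheaf $A$ of Abelian groups, so that its stalks are subgroups of $A$.

\begin{lemma}\label{INTERVAL}
Suppose that the base is an open interval and that $E$ is \emph{increasing}: $E_t\subseteq E_{t'}$ for $t\le t'$. Then $H^*_c(E)$ is concentrated in degree one, where it is the subgroup $\bigcup_tE_t$ of $H^1_c(A)=A$.
\end{lemma}
\begin{proof}
For $a\in A$, the set of $t$ with $a\in E_t$ is empty or a final open subinterval. Since $H^*_c$ commutes with filtered colimits, we may assume that $E$ is generated by finitely many such $a$. It then has a finite filtration whose quotients are constant sheaves on final open subintervals, extended by zero. The cohomology of each quotient is its coefficient group, placed in degree one.
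\end{proof}

\begin{lemma}\label{HOMOTOPY}
Suppose that the base $C$ is compact Hausdorff and has a contraction $H:C\times[0,1]\to C$ to a point $o$ with $E_{H(b,t)}\subseteq E_b$ for all $b,t$. Then $H^0(C,E)=E_o$ and $H^{>0}(C,E)=0$.
\end{lemma}
\begin{proof}
The first claim holds because $C$ is connected and $E_o$ lies in every stalk. The inclusion $H^{-1}E\subseteq\mathrm{pr}^{-1}E$ gives a map
\[ H^*(C,E)\to H^*(C\times[0,1],\mathrm{pr}^{-1}E)=H^*(C,E). \]
Restriction to $t=0$ shows that it is the identity, and restriction to $t=1$ that it factors through the cohomology of the point $o$.
\end{proof}

\subsection{Non-critical sheaves}

A \emph{normed sheaf} on a locally compact metric space is an Abelian sheaf $F$ with ultrametric seminorms $|\cdot|_b$ on its stalks, such that $|s|_b$ is continuous in $b$ for each section $s$. For a continuous real function $\varphi$, put
\[ F^\varphi=\{s\ :\ |s|_b<e^{-\varphi(b)}\text{ for all }b\}. \]
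In particular, $F^0$ consists of the sections of norm less than one. We call $F$ \emph{complete} if $F=\lim_rF/F^r$, where $r$ runs over constants.

\begin{defn}
An \emph{$\epsilon$-step} on an open set $V$ is a pair $\varphi\le\psi$ of $\epsilon$-Lipschitz functions on $V$ that agree outside a compact subset of $V$. A normed sheaf is \emph{$\epsilon$-non-critical} if $H^*_c(V,F^\varphi/F^\psi)=0$ for every open $V$ and every $\epsilon$-step on $V$.
\end{defn}

We use two reductions to check this. First, say that $F$ is the \emph{orthogonal sum} of direct summands $F_\mu$ if each section is the locally uniformly convergent sum of its components $s_\mu$, and $|s|=\max|s_\mu|$. Then $F^\varphi/F^\psi=\bigoplus F_\mu^\varphi/F_\mu^\psi$, so the summands may be treated separately. Second, by base change for direct images with proper support, $H^*_c$ vanishes as soon as it vanishes on all fibres of a continuous map of locally compact Hausdorff spaces. In practice these fibres will be lines.

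Say that $F$ \emph{decays along} a path $\ell$, defined on $\R$, if $\ell^{-1}F$ is an increasing subsheaf of a constant sheaf and
\[ |s|_{\ell(t')}\le e^{t-t'}|s|_{\ell(t)}\qquad\text{for }t\le t',\ s\in F_{\ell(t)}. \]

\begin{lemma}\label{LINE}
Suppose that $F$ decays along $\ell$, and that $\ell$ is $\kappa$-Lipschitz on each component of $\ell^{-1}V$. Then $H^*_c(\ell^{-1}V,\ell^{-1}(F^\varphi/F^\psi))=0$ for every $(2\kappa)^{-1}$-step on $V$.
\end{lemma}
\begin{proof}
On a component $(t_0,t_1)$ of $\ell^{-1}V$, the functions $\log|s|+\varphi$ and $\log|s|+\psi$ decrease at rate at least $1/2$. So $F^\varphi$ and $F^\psi$ pull back to increasing sheaves, and by lemma \ref{INTERVAL} it is enough that their stalks have the same union. If $t_1=\infty$, this follows from the rate of decrease. Otherwise $\ell(t_1)\notin V$, so $\varphi\ell=\psi\ell$ near $t_1$.
\end{proof}

The property passes from local to global, and is unaffected by twisting.

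\begin{lemma}\label{PATCH}
Let $\varphi\le\psi$ be an $\epsilon/2$-step on $B$. Let $A$ be an Abelian sheaf with subsheaves $A^\theta$, indexed by the continuous functions $\varphi\le\theta\le\psi$. Suppose that these data are locally isomorphic to $F^\varphi/F^\psi\supseteq F^\theta/F^\psi$, with $F$ $\epsilon$-non-critical. Then $H^*(B,A)=0$.
\end{lemma}
\begin{proof}
Choose Lipschitz functions $\chi_1,\dots,\chi_m\ge0$, each compactly supported in an open set where $A$ has the stated form, whose sum is $1$ on the support of $\psi-\varphi$. For large $K$, the functions
\[ \varphi+\frac{l+\chi_1+\cdots+\chi_j}{K}(\psi-\varphi),\qquad 0\le l<K,\quad 0\le j\le m, \]
are $\epsilon$-Lipschitz. They form a chain from $\varphi$ to $\psi$, in which consecutive terms $\theta\le\theta'$ differ only on the support of one $\chi_j$. So each $A^\theta/A^{\theta'}$ has no cohomology.
\end{proof}

\subsection{Torsors and gerbes}

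A \emph{norm} on a sheaf of groups $G$ is a family of functions $|\cdot|_b:G_b\to[0,1)$, continuous along sections and invariant under inversion and conjugation, with $|gg'|\le\max(|g|,|g'|)$. Normal subgroups $G^\varphi$ are defined as before.

\begin{defn}\label{DEF_G}
We call $G$ \emph{non-critical} if there is one $\epsilon>0$ with the following property. Locally there exist a complete, $\epsilon$-non-critical $F$ and an isomorphism $e:F^0\to G$ of sheaves of sets such that $e(0)=1$ and
\[ |e(s)^{-1}e(s')|=|s-s'|,\qquad |e(s+s')^{-1}e(s)e(s')|\le\max(|s|,|s'|)^2. \]
\end{defn}

In that case $G=\lim G/G^r$, and $e$ induces isomorphisms of groups $F^\varphi/F^\psi\cong G^\varphi/G^\psi$ whenever $0<\varphi\le\psi\le2\varphi$.

\begin{prop}\label{TORSOR}
Let $G$ be non-critical on a metric space $B$ whose closed balls are compact. Every $G$-torsor has exactly one global section.
\end{prop}
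\begin{proof}
Let $P$ be a torsor and $o\in B$. Take a locally finite covering by relatively compact open sets, with a section of $P$ near the closure of each. On any bounded set, the differences of these sections have norm bounded away from $1$. They therefore define a section of $P/G^{\varphi_0}$ for some positive $\epsilon/2$-Lipschitz function $\varphi_0$, which we can take to be a decreasing function of $d(o,-)$. Put
\[ \varphi_j=\max\left(\varphi_0,\ R_j-\tfrac\epsilon2d(o,-)\right), \]
where $0=R_0<R_1<\cdots$ tends to infinity so slowly that $\varphi_{j+1}\le2\varphi_j$. This is possible because $\varphi_0$ has a positive lower bound on each ball.

By lemma \ref{PATCH}, $G^{\varphi_j}/G^{\varphi_{j+1}}$ has no cohomology. So every section of $P/G^{\varphi_j}$ lifts uniquely to $P/G^{\varphi_{j+1}}$. Since $\varphi_j\to\infty$ locally uniformly, $P=\lim P/G^{\varphi_j}$, and hence $\Gamma(P)=\Gamma(P/G^{\varphi_0})$. This gives existence. Any two sections of $P$ agree modulo $G^{\varphi_0}$ for small enough $\varphi_0$, which gives uniqueness.
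\end{proof}

Recall that a \emph{gerbe} is a stack of groupoids in which objects exist locally and any two are locally isomorphic.

\begin{prop}\label{GERBE}
Let $\sh X$ be a gerbe on a compact metric space $B$, whose automorphism sheaves carry norms that are respected by isomorphisms. Suppose that near each point $b$ there is an object whose automorphism sheaf $G$ is non-critical, and that $b$ has arbitrarily small compact neighbourhoods $C$ with
\[ H^1(C,G^r/G^{2r})=0\quad\text{for all }r>0. \]
Then $\sh X$ has a global object, unique up to unique isomorphism.
\end{prop}
\begin{proof}
By compactness, one $\epsilon$ serves everywhere. Uniqueness is proposition \ref{TORSOR}, applied to the sheaf of isomorphisms between two objects.

Let $\sh X_r$ be the gerbe obtained by dividing morphisms by $G^r$. Choose objects on a finite open covering. After refining it, we can choose isomorphisms on the pairwise intersections. After shrinking it, their failure to form a cocycle has norm less than $e^{-r}$ for some $r>0$. We obtain a global object $x_0$ of $\sh X_r$.

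Put $r_j=2^jr$. The local lifts to $\sh X_{r_{j+1}}$ of a global object $x_j$ of $\sh X_{r_j}$ form a gerbe, banded by an Abelian sheaf $A$ that is locally $G^{r_j}/G^{r_{j+1}}$. Such a gerbe has a global object if $H^2(B,A)=0$ \cite[IV.3.4]{Gir}. The filtration of $A$ by norm is globally defined, so this vanishing follows from lemma \ref{PATCH}. We get a compatible sequence $(x_j)$.

It remains to pass to the limit. Let $Y$ be an object near $b$ as in the statement, and choose $C$ so small that $Y\cong x_0$ in $\sh X_r$ over $C$. The obstruction to lifting an isomorphism $Y\cong x_j$ over $C$ to an isomorphism $Y\cong x_{j+1}$ lies in $H^1(C,G^{r_j}/G^{r_{j+1}})=0$. So on the interior of $C$ we have compatible isomorphisms $Y\cong x_j$ for all $j$. Where two such interiors meet, completeness turns these into an isomorphism between the two local objects. The cocycle condition holds modulo every $G^{r_j}$, hence exactly, and the local objects glue.
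\end{proof}

\begin{remark}\label{METRIC}
Our compact bases will come with charts in subsets of Euclidean spaces and locally bi-Lipschitz transition maps. Embedding the base in a Euclidean space by means of Lipschitz bump functions gives a metric that is locally bi-Lipschitz to those of the charts. Non-criticality can then be checked in finitely many charts, each with its own metric and its own $\epsilon$.
\end{remark}

\section{From torus fibrations to affine manifolds}\label{TORIC}

\subsection{Toric models}

Let $P$ be a finitely generated, saturated monoid with group $M=\Z^n$. Write $Y_P$ for the analytification of $\mathrm{Spec}\,k[P]$, $\partial Y_P$ for the complement of its open torus, and
\[ \pi:Y_P\to N_P=\Hom(P,\R\cup\{-\infty\}),\qquad y\mapsto(m\mapsto\log|z^m(y)|) \]
for the tropicalisation. It is proper and surjective. The vector space $N_\R=\Hom(M,\R)$ is dense in $N_P$ and acts on it by translation.

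For $b\in N_P$, let $P_b$ be the localisation of $P$ at the elements that are finite at $b$. Upper bounds on a finite set of generators of $P_b$ cut out a basis of compact \emph{polyhedral neighbourhoods} $C$ of $b$. The space $\pi^{-1}C$ is affinoid, and the monomials $z^m$, $m\in P_b$, are an orthogonal basis of its algebra for the supremum norm (cf.~\cite[\S6]{Rab}). Each monomial attains its supremum at a vertex of $C\cap N_\R$, and $|\sum a_mz^m|_b=\max|a_m|e^{m(b)}$.

Let $\sh A\subset\sh O$ be the sheaf of monomials, with stalks $k^\times z^{P_b}$.

\begin{defns}\label{DEF_AFF}
A \emph{$k$-affine manifold with boundary} is a space $B$ with a sheaf of monoids $\sh A\supseteq k^\times$ and a homomorphism $|\cdot|$ from $\sh A$ to the non-negative continuous functions, locally isomorphic to an open subset of some $N_P$. A morphism is a continuous map $f$ with a homomorphism $f^{-1}\sh A'\to\sh A$ that preserves $k^\times$ pointwise and respects $|\cdot|$. The manifold is \emph{boundaryless} if $P=M$ in all charts.

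A \emph{torus fibration} is an analytic space $X$ with a closed analytic subset $\partial X$ and a continuous map $\pi:X\to B$, locally on $B$ isomorphic to the restriction of some $(Y_P,\partial Y_P,\pi)$ to an open subset of $N_P$.
\end{defns}

A morphism from an open set $V\subseteq N_P$ to $N_{P'}$ gives a homomorphism $P'\to\sh O(V)$, hence a non-boundary morphism $\pi^{-1}V\to Y_{P'}$ covering it. Glueing yields the functor $B\mapsto X_B$.

For any torus fibration, let $\sh M\subset\sh O$ be the sheaf of functions invertible off $\partial X$.

\begin{lemma}\label{UNITS}
In a chart, $\sh M=\sh A\cdot(1+\sh O^0)$. For any homomorphism $u:M\to1+\sh O^0(V)$, the substitution $z^m\mapsto u(m)z^m$ is an automorphism of the fibration over $V$.
\end{lemma}
\begin{proof}
Let $g$ be a section of $\sh M$ over a polyhedral neighbourhood $C$ of $b$. A unit on an affinoid torus has one strictly dominant term. As $C\cap N_\R$ is connected, a single term $az^m$ of $g$ dominates at all its points. For any other term $a'z^{m'}$, the function $m'-m$ is then bounded above on $C\cap N_\R$, so it lies in $P_b$. The series $g/az^m-1$ converges with norm less than one at the vertices, and therefore on $C$.

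The substitution preserves $\pi$ and $\partial Y_P$. On the algebra of $\pi^{-1}C$ it differs from the identity by an operator of norm less than one, so it is invertible.
\end{proof}

It follows that changes of chart are locally Lipschitz, when $N_P$ is embedded in Euclidean space by the functions $e^m$ for generators $m$ of $P$. It also follows that the interior of the base is an integral affine manifold. A boundaryless base is \emph{complete} if the universal cover of each component is affinely isomorphic to $\R^n$.

\subsection{Small units}

Put $\sh U=(1+\sh O^0)/(1+\lie m)$. The norm of a germ of $\sh U$ is the least value of $|u-1|_b$ over its representatives $u$.

\begin{prop}\label{VANISH}
Let $X\to B$ be a torus fibration, with $B$ compact, or boundaryless and complete. For any local system of lattices $L$ on $B$, every torsor under $\sHom(L,\sh U)$ has exactly one section.
\end{prop}
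\begin{proof}
In a chart, $\sh O$ is the orthogonal sum of $k$ and the sheaf $\sh O'$ of series without constant term. The map $e(g)=1+g$ is a bijection $(\sh O')^0\to\sh U$. We have
\[ |e(g)^{-1}e(g')|=\min_{\lambda\in1+\lie m}\max(|1-\lambda|,|g'-\lambda g|)=|g'-g|, \]
and the other estimate of definition \ref{DEF_G} is clear. We check that $\sh O'$ is complete and non-critical.

\emph{Completeness.} Let $(s_r)$ be compatible sections of $\sh O'/(\sh O')^r$ over a polyhedral neighbourhood $C$ of $b$. On a compact connected subset of $C\cap N_\R$, the coefficient of $z^m$ in $s_r$ is well defined and constant modulo a ball whose radius tends to zero with $e^{-r}$. It therefore has a limit $a_m\in k$ that is independent of the point. Each $s_r$ is represented, on each of finitely many open sets covering $C$, by a finite sum of regular monomials. Hence $|a_mz^m|<e^{-r}$ on $C\cap N_\R$ for almost all $m$. Moreover every $a_mz^m$ is bounded near $b$, which forces $a_m=0$ for $m\notin P_b$. So $\sum a_mz^m$ converges on $C$, and on the interior it is the unique section inducing all the $s_r$.

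\emph{Non-criticality.} The sheaf $\sh O'$ is the orthogonal sum of the sheaves $F_m$, $m\ne0$, of regular constant multiples of $z^m$. The quotient $F_m^\varphi/F_m^\psi$ has zero stalks off the open set $W$ where $z^m$ is invertible. Choose $v\in N_\R$ with $m(v)=-1$ and Euclidean length at most one. Translation by $\R v$ identifies $W$ with $\{m=0\}\times\R$, and $F_m$ decays along each orbit. In a relatively compact part of $N_P$, the speed of these orbits is bounded independently of $m$. So lemma \ref{LINE} applies.

Since $\sHom(L,\sh U)$ is locally a finite power of $\sh U$, the compact case follows from proposition \ref{TORSOR} and aside \ref{METRIC}. In the complete case, pull back to the universal cover $\R^n$. There the charts can be taken to be translations, so $\epsilon=1/2$ serves everywhere. The unique section upstairs is invariant under deck transformations, and descends.
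\end{proof}

\subsection{Morphisms}

The next statement needs no hypothesis on the bases. Applied to the identity, it shows that a pair $(X,\partial X)$ has at most one torus fibration.

\begin{prop}\label{DESCENT}
Every non-boundary morphism $\Phi:X\to X'$ between total spaces of torus fibrations covers a unique continuous map $f:B\to B'$.
\end{prop}
\begin{proof}
As $\pi$ is a quotient map, we must show that $\pi'\Phi$ is constant on its fibres. We may extend $k$, and so assume that it is algebraically closed with $|k^\times|=\R_{>0}$. Then $k$-points are dense in every fibre.

\emph{Discs.} Let an open disc $D$ map to $X'\setminus\partial X'$. Being a tree, $D$ is simply connected and locally path connected. Its map to the interior of $B'$ therefore lifts to the universal cover. Each co-ordinate of the developing map pulls back to a function on $D$ that is locally $\log|g|$ plus a constant, with $g$ invertible, and so is harmonic. A smaller open disc has only one boundary point in $D$, so by the maximum principle \cite[ch.~7]{BR} this function is constant. Thus $D$ maps to one point of $B'$.

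\emph{Interior fibres.} Every $k$-point of a circle $\{|z|=\rho\}$ lies in an open disc whose closure contains the Gauss point. So a circle in $X\setminus\partial X$ also maps to one point of $B'$. An interior fibre is a product of circles, and we can join any two of its $k$-points by changing one co-ordinate at a time.

\emph{Boundary fibres.} Let $b$ lie in the stratum of a cone $\sigma$. Fix a lift $\tilde b\in N_\R$ of $b$, a cocharacter $\lambda$ in the relative interior of $\sigma$, and $0\ne t\in\lie m$. Each $k$-point $y$ over $b$ is the limit of a sequence $\lambda(t^j)\tilde y$, with $\tilde y$ a $k$-point over $\tilde b$. The images of these points under $\pi$ do not depend on $y$. By the previous case, neither do their images under $\pi'\Phi$, nor the limit of those images.
\end{proof}

\subsection{The equivalence}

\begin{thm}\label{MAIN}
Let $B$ be compact, or boundaryless and complete.
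\begin{enumerate}
\item A torus fibration $X\to B$ has a unique subsheaf $\sh A\subset\sh O$ that is locally the sheaf of monomials of a chart. In particular, $X\cong X_B$ for the $k$-affine manifold $(B,\sh A)$.
\item For any $k$-affine manifold with boundary $B'$, every non-boundary morphism $X_B\to X_{B'}$ comes from a unique morphism $B\to B'$.
\end{enumerate}
\end{thm}
\begin{proof}
By lemma \ref{UNITS} there is an exact sequence
\[ 1\to\sh U\to\sh M^\mathrm{gp}/k^\times\to\Lambda\to0, \]
where $\Lambda$ is a local system, equal to $M$ in a chart. A subsheaf $\sh A$ as in the statement gives a splitting with image $\sh A^\mathrm{gp}/k^\times$, and is recovered from it as $\sh A^\mathrm{gp}\cap\sh M$. Conversely, a splitting has the local form $m\mapsto u(m)z^m$, and by lemma \ref{UNITS} these functions are the monomials of another chart. The local splittings form a torsor under $\sHom(\Lambda,\sh U)$. Proposition \ref{VANISH} now gives the first statement.

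Let $\Phi$ be a non-boundary morphism. It covers a map $f$ by proposition \ref{DESCENT}, and it induces $f^{-1}\sh A'\to\sh M$. This homomorphism preserves $|\cdot|$, since monomials have constant absolute value on fibres. Composing with the projection given by the splitting, we get a homomorphism
\[ f^{-1}\Lambda'=f^{-1}(\sh A')^\mathrm{gp}/k^\times\to\sh M^\mathrm{gp}/k^\times\to\sh U. \]
It is trivial by proposition \ref{VANISH}. So $\Phi^*$ carries $\sh A'$ into $\sh A$, and defines a morphism $B\to B'$. Finally, a morphism into a toric model is determined by the pullbacks of the monomials.
\end{proof}

Suppose that $|k^\times|=|t|^\Z$. A $\Z$-affine manifold $B$ in the sense of \cite{Mac2} becomes $k$-affine by extension of constants along $t^\Z\subset k^\times$. The resulting space $B_k$ is the base change of Macpherson's rigid space along $\F_1(\!(t)\!)\to k$, since both are glued from the same domains by the same monomials.

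\begin{cor}
For all $\Z$-affine manifolds $B,B'$, every morphism $B_k\to B'_k$ covers a $\Z$-affine map $f$. In particular, $B_k\cong B'_k$ if and only if $B\cong B'$. If $B$ is compact or complete, the morphisms covering $f$ are in bijection with $\Hom(f^{-1}\Lambda',\sh O_k^\times)$.
\end{cor}
\begin{proof}
The map of proposition \ref{DESCENT} is $\Z$-affine by lemma \ref{UNITS}. Two $k$-affine morphisms covering $f$ differ by a homomorphism from $f^{-1}\Lambda'$ to the sheaf of monomials of absolute value identically one, which is $\sh O_k^\times$.
\end{proof}

\begin{eg}\label{SHARP}
Over a bounded open subset of $\R^n$, lemma \ref{UNITS} provides non-monomial automorphisms, so uniqueness and fullness fail.

Existence can fail too. Cover $\R^2\setminus0$ by the slit plane $V_1=\R^2\setminus(\R_{\le0}\times0)$ and the half-plane $V_2=\R_{<0}\times\R$. Glue the standard fibrations by the identity over the lower component of $V_1\cap V_2$, and by $(x,y)\mapsto(x,y(1+x))$ over the upper one. No non-constant monomial is bounded on $V_1$, so $\sh U(V_1)=1$, and a sheaf $\sh A$ would have to contain $y$ over $V_1$. Its continuation to $V_2$ from below is again $y$. Over the upper component $\sh A$ would then contain $1+x$, which is a non-constant function of absolute value one. This is impossible.
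\end{eg}

\section{Standard singularities}\label{LOCAL}

From now on $k$ has residue characteristic zero, so that non-zero integers have absolute value one.

\subsection{The models}\label{STD}

Fix integers $s,d\ge0$ and $p_i,q_i\ge1$ for $1\le i\le s$. Let $Z$ be the torus with co-ordinates $z_{ij}$ ($1\le j\le q_i$) and $w_1,\dots,w_d$, and put $z_{i0}=1$. Let $Y$ be the analytification of the smooth variety
\[ \prod_{a=0}^{p_i}x_{ia}=f_i:=\sum_{j=0}^{q_i}z_{ij},\qquad 1\le i\le s, \]
in the product of $Z$ with an affine space. Omitting one $x_{ia_i}$ for each $i$ leaves a system of \emph{torus co-ordinates} $y$. The form $\Omega=\bigwedge d\log y$ is, up to sign, independent of the choice. It is a Poincar\'e residue, regular and nowhere zero on $Y$.

Write $c$ for the vector of all $c_{ij}=\log|z_{ij}|$ and $\log|w_l|$, and put $\tau_i(c)=\max_jc_{ij}$. Fix Lipschitz functions $h_{ia}(c)$; they determine the position of the discriminant. The base is
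\[ N=\Big\{(u,c)\ :\ \sum_au_{ia}=\tau_i(c)\text{ for all }i\Big\}, \]
with the metric of the ambient Euclidean space. For $b=(u,c)$, let $I_i(b)$ be the set of $a$ that minimise $u_{ia}-h_{ia}(c)$, and $J_i(b)$ the set of $j$ that maximise $c_{ij}$. The \emph{discriminant} is the codimension two subset
\[ \Delta=\{b\ :\ |I_i(b)|\ge2\text{ and }|J_i(b)|\ge2\text{ for some }i\}. \]

Define $\pi:Y\to N$ by $u_{ia}=\max(\log|x_{ia}|,h_{ia}(c)+\lambda_i)$, with $\lambda_i$ the largest number for which $\sum_au_{ia}=\tau_i(c)$. Explicitly,
\[ \lambda_i=\min_{A\ne\emptyset}\frac1{|A|}\Big(\tau_i(c)-\sum_{a\in A}h_{ia}(c)-\sum_{a\notin A}\log|x_{ia}|\Big). \]
So $\pi$ is continuous and proper, with fibres
\begin{equation}\label{FIBRE}
\pi^{-1}b=\{\log|(z,w)|=c,\quad \log|x_{ia}|\le u_{ia}\text{ with equality for }a\notin I_i(b)\}.
\end{equation}
If $|J_i(b)|=1$, equality holds for all $a$, and $I_i(b)$ plays no r\^ole. Thus over the dense open set where all $|J_i|=1$, any system of torus co-ordinates is a toric chart.

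We call $(Y,\pi,\pm\Omega)$ a \emph{standard model}. The following changes take it to another standard model, with new functions $h$:
\begin{itemize}
\item permuting the indices $i$, or the indices $a$ for a given $i$;
\item permuting the indices $j$ for a given $i$, and then dividing $x_{i0}$ and the $z_{ij}$ by the new $z_{i0}$;
\item replacing the $w_l$ with other monomials, coefficients allowed, that complete the $z_{ij}$ to co-ordinates on $Z$.
\end{itemize}
A point is \emph{central} if every $I_i$ and $J_i$ contains all the indices.

\begin{lemma}\label{CENTRE}
The germ of a standard model at any $b\in N$ is isomorphic to the germ of a standard model at a central point. If $b\notin\Delta$, the new model has $s=0$.
\end{lemma}
\begin{proof}
We may assume that $0$ lies in $I_i=I_i(b)$ and in $J_i=J_i(b)$. Near $b$, the function $g_i=1+\sum_{j\notin J_i}z_{ij}$ lies in $1+\sh O^0$, and the $x_{ia}$ with $a\notin I_i$ are invertible. Substitute
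\[ z'_{ij}=z_{ij}/g_i\quad(0\ne j\in J_i),\qquad x'_{i0}=g_i^{-1}x_{i0}\prod_{a\notin I_i}x_{ia}, \]
and keep the other variables. The equations become $\prod_{I_i}x'_{ia}=\sum_{J_i}z'_{ij}$, and the variables that no longer occur join the $w_l$. If $|I_i|=1$ or $|J_i|=1$, eliminate $x'_{i0}$ and move the other variables of that equation to the $w_l$ as well. The substitution is triangular, so it preserves $\pm\Omega$. By \eqref{FIBRE} it matches the fibres near $b$, once $h_{i0}$ is replaced with $h_{i0}+\sum_{a\notin I_i}u_{ia}$.
\end{proof}

\subsection{Weights}

Let $T$ be the torus that rescales the $x_{ia}$ and fixes each product $\prod_ax_{ia}$. A \emph{weight}, or character of $T$, is an integer vector $\mu=(\mu_{ia})$, taken up to adding a constant for each $i$. Let $R_c$ be the ring of Laurent series in $z,w$ that converge near $c$, with its multiplicative Gauss norm $|\cdot|_c$.

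\begin{lemma}\label{WEIGHTS}
The sheaf $\sh O$ is the orthogonal sum of its weight sheaves $\sh O_\mu$. At $b=(u,c)$ we have
\[ \sh O_{\mu,b}=x^\mu\prod_if_i^{-\min\{\mu_{ia}\,:\,a\in I_i(b)\}}R_c,\qquad |x^\mu\eta|_b=e^{\mu\cdot u}|\eta|_c. \]
\end{lemma}
\begin{proof}
The affinoid torus in $T$ preserves each fibre. Pulling back a function along the action and expanding in characters gives the orthogonal decomposition.

The formulas do not depend on the representative $\mu$, so take the one whose minimum on each $I_i(b)$ is zero, attained at $a_i$. By \eqref{FIBRE}, a germ at $b$ is the restriction of a series converging on a slightly larger product of discs and annuli. Its weight $\mu$ part is $x^\mu$ times a power series in the products $\prod_ax_{ia}$, with coefficients in $z,w$. This series converges on radii greater than $e^{\tau_i(c)}=|f_i|_c$, so substituting $f_i$ gives an element of $R_c$. Finally, $|x^\mu|\le e^{\mu\cdot u}$ on the fibre. Equality holds where $\log|x_{ia}|=u_{ia}$ for all $a\ne a_i$, and this locus surjects onto the fibre of $Z$ over $c$.
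\end{proof}

Thus $|\cdot|_b$ is the Gauss norm in any system of torus co-ordinates. It is multiplicative, and the operators $y\partial_y$ do not increase it. For a non-zero germ $g$, the function $\log|g|$ is piecewise affine. Applying this to the co-ordinates shows that a local isomorphism of the fibrations is locally bi-Lipschitz on the bases.

\begin{lemma}\label{MAX}
Let $g,g'$ be sections of $\sh O$ on an open set, with $g'$ of pure weight. If $|g|<|g'|$ off $\Delta$, then $|g|<|g'|$ everywhere.
\end{lemma}
\begin{proof}
At $b=(u,c)$, choose $\mu$ with $|g_\mu|_b=|g|_b$, which we may assume non-zero. For fixed $c$, the function $\log|g_\mu|-\log|g'|$ is affine in $u$. It is negative at both points $(u\pm v,c)$ for small generic $v$, since these lie off $\Delta$.
\end{proof}

\paragraph{Vector fields} The norm $|\xi|_b$ of a vector field is its operator norm on $\sh O_b$. It equals $\max|\xi y/y|_b$ over any system of torus co-ordinates. The norm of an automorphism $\alpha$ over the base is the operator norm of $\alpha^*-1$. By lemma \ref{WEIGHTS}, it is the maximum of $|\alpha^*y-y|_b/|y|_b$ over all co-ordinates $y$ of $Y$, whenever that maximum is less than one.

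Since $Y$ is reduced, its algebras of functions are complete for locally uniform convergence. So the exponential and logarithm series converge on operators of norm less than one, and exchange derivations with algebra automorphisms. Evaluating such an algebra automorphism on the co-ordinates gives a map to $Y$, which preserves fibres by \eqref{FIBRE}. Hence $\exp$ is a bijection from vector fields of norm less than one to automorphisms of norm less than one. Expanding the series shows that it satisfies the estimates of definition \ref{DEF_G}.

\subsection{The $k$-affine structure}

We recall a construction from \cite[\S7]{KS}. In a boundaryless toric chart, let $\Res(g\bigwedge d\log y)$ be the constant term of $g$. Up to sign, $\Res$ is independent of the chart. Indeed, by lemma \ref{UNITS} a change of chart is a monomial map composed with some $\exp\xi$. The latter changes a top form by an exact form, and exact forms have no constant term.

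Off $\Delta$, put $\langle g\rangle=\Res(g\Omega)/\Res\Omega$ and
\[ \sh A=\sh O^\times/\{\exp g\ :\ g\in\sh O^0,\ \langle g\rangle=0\}. \]
By lemma \ref{CENTRE} there are toric charts in which $\Omega=\pm\bigwedge d\log y$, and the monomials of such a chart map isomorphically to $\sh A$. So $\sh A$ is a $k$-affine structure on $N\setminus\Delta$, which depends only on $\pi$ and $\pm\Omega$. Note also that $\langle g\rangle$ is the constant term of the weight zero part of $g$, so it extends across $\Delta$.

The monomials in $z,w$ form a constant subsheaf $\sh A_0\subseteq\sh A$, and the quotient is the constant sheaf of weights. Where $J_i=\{j\}$, the series $\log(f_i/z_{ij})$ has no constant term, so that
\begin{equation}\label{RELATION}
\prod_a[x_{ia}]=z_{ij}\quad\text{in }\sh A.
\end{equation}
On a dense open subset of $\Delta$ we have $I_i=\{a,a'\}$ and $J_i=\{j,j'\}$ for one $i$, and all the other sets are singletons. A small loop around such a point uses \eqref{RELATION} once with $j$ and once with $j'$. Its monodromy therefore multiplies a section of weight $\mu$ by
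\begin{equation}\label{MONODROMY}
(z_{ij}/z_{ij'})^{\pm(\mu_{ia}-\mu_{ia'})}.
\end{equation}
In particular, $\Delta$ is exactly the set of points near which $\pi$ is not a boundaryless torus fibration.

\begin{prop}\label{LIFT}
Let $\gamma$ be a homeomorphism between open subsets of standard bases $N,N'$ that matches the discriminants, together with an isomorphism of the $k$-affine structures off them. Locally, $\gamma$ is induced by an isomorphism of fibrations preserving $\pm\Omega$.
\end{prop}
\begin{proof}
By lemma \ref{CENTRE} we may work at a central point $b$ with central image. As co-ordinates on $N$, use $c$ and the vectors $(u_{ia}-h_{ia}(c))_a$ modulo constants. Let $V$ be a small product of balls about $b$.

\emph{Linear algebra.} By \eqref{MONODROMY}, $\sh A_0$ is the group of invariants of the local monodromy at $b$. So $\gamma$ identifies $\sh A_0$ with $\sh A_0'$, and identifies the lattices of weights. It follows that $\gamma$ covers an affine map of the $c$-spaces. On each fibre of $c$ it is affine, with linear part dual to the map on weights. This is clear for fibres that miss $\Delta$, and follows for the others by continuity.

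By \eqref{MONODROMY} again, $\gamma$ matches the two sets of tensors $(e_{ia}-e_{ia'})\otimes(z_{ij}/z_{ij'})$, where $e_{ia}-e_{ia'}$ is regarded as a cocharacter of $T$. Both factors are primitive. So $\gamma$ matches the root systems $\coprod A_{p_i}$ formed by the first factors, the root systems $\coprod A_{q_i}\subset\sh A_0$ formed by the second, and the pairing of their components. An automorphism of a root system of type $A$ is a permutation times a sign. After the changes listed in \S\ref{STD}, we may therefore assume that $Y=Y'$, that $\gamma$ fixes the $w_l$, and that it acts by a sign on each component. In rank one this sign can be absorbed into the permutation.

The remaining signs are positive. The image of $\Delta$ in $c$-space is $\bigcup_i\{|J_i|\ge2\}$, and for $q_i\ge2$ this is not preserved by a sign change in the $i$th factor. Likewise, over a point $c$ with $|J_i|\ge2$ for exactly one $i$, the fibre of $\Delta$ is the tropical hyperplane $\{|I_i|\ge2\}$. For $p_i\ge2$ it is not, near its apex, a translate of its negative.

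\emph{The lift.} Now $\gamma$ fixes $\sh A_0$ and is a translation on each fibre of $c$. Over the points $c$ just considered it takes apex to apex. By continuity, $I'_i\circ\gamma=I_i$ wherever $|J_i|\ge2$. The class $[x_{ia}]$ is a section of $\sh A$ over
\[ V_{ia}=(V\setminus\Delta)\cap\big(\{a\notin I_i\}\cup\{|J_i|=1\}\big), \]
and $\gamma$ takes this set into its counterpart. It is connected: in $V$, the set $\{a\notin I_i\}$ is connected and meets each of the convex sets $\{J_i=\{j\}\}$, and $\Delta$ has codimension two. Hence $\gamma^*[x'_{ia}]=m_{ia}[x_{ia}]$ for a single monomial $m_{ia}\in\sh A_0$, and \eqref{RELATION} gives $\prod_am_{ia}=1$.

The substitution $x'_{ia}=m_{ia}x_{ia}$ is therefore an isomorphism $Y\to Y'$, and it preserves $\Omega$. It covers $\gamma$ by \eqref{FIBRE}, because $I_i$ matters only where $|J_i|\ge2$. It induces the given map on $\sh A$ over a dense open set, and so everywhere off $\Delta$.
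\end{proof}

\subsection{Automorphisms}

Let $\sh O'\subset\sh O$ be the kernel of $\langle\cdot\rangle$. Let $\lie g$ be the sheaf of vector fields $\xi$ that are divergence-free for $\Omega$ and satisfy $\langle\xi g/g\rangle=0$ for all local units $g$ off $\Delta$.

If $\xi$ is divergence-free, then $(\xi g)\Omega$ is exact, so $\langle\xi g\rangle=0$ for every $g$. Hence the locally constant function $\langle\xi g/g\rangle$ depends only on the leading monomial of $g$. It is therefore enough to test the second condition on one system of torus co-ordinates, over the set where all $|J_i|=1$.

\begin{lemma}\label{AUT}
The sheaf $G$ of automorphisms over $N$ that preserve $\pm\Omega$ and act trivially on $\sh A$ is $\exp\lie g^0$.
\end{lemma}
\begin{proof}
Let $\alpha$ act trivially on $\sh A$. Off $\Delta$ it has norm less than one, so $|\alpha^*y-y|<|y|$ there for every co-ordinate $y$ of $Y$. By lemma \ref{MAX} this holds on $\Delta$ too. Thus $\alpha=\exp\xi$ with $|\xi|<1$.

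Such an automorphism acts on top forms by the exponential of the Lie derivative, an operator of norm less than one. So it preserves $\pm\Omega$ if and only if $\divg\xi=0$. In that case, for any unit $g$,
\[ \langle\log(\alpha^*g/g)\rangle=\sum_{n\ge1}\frac1{n!}\langle\xi^{n-1}(\xi g/g)\rangle=\langle\xi g/g\rangle.\qedhere \]
\end{proof}

\subsection{Non-criticality}

Let $F$ be either $\sh O'$ or $\lie g$. It is the orthogonal sum of its weight sheaves $F_\mu$. From here on we normalise weights by $\min_a\mu_{ia}=0$.

\begin{prop}\label{NONCRIT}
The sheaf $F$ has the following properties.
\begin{enumerate}
\item It is $\epsilon$-non-critical for some $\epsilon>0$.
\item A central point has arbitrarily small compact neighbourhoods $C$ with $H^{>0}(C,F_\mu^r)=0$ for all $\mu$ and all $r\in\R$.
\end{enumerate}
\end{prop}

Before the proof, we describe how $F_\mu$ varies with $u$ and with $c$.

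\paragraph{Varying $u$} Write a function of weight $\mu$ as $x^\mu\eta$, and record a field of weight $\mu$ by the functions $\eta_y=x^{-\mu}\xi y/y$, for all co-ordinates $y$ of $Y$. By lemma \ref{WEIGHTS}, the field is regular at $b$ if and only if
\begin{equation}\label{REGULAR}
\eta_y\in\prod_if_i^{-n_i}R_c,\qquad n_i=\min_{a\in I_i(b)}(\mu_{ia}+\delta_{y,x_{ia}}),
\end{equation}
for every $y$. For a function, omit the Kronecker symbol. The other conditions defining $F_\mu$ do not involve $u$. After multiplication by a fixed power of $\prod f_i$, the $\eta$ are Laurent series, so $F_\mu$ is a subsheaf of a constant sheaf. The norm is $e^{\mu\cdot u}\max|\eta_y|_c$. From \eqref{REGULAR} we read off:
\begin{itemize}
\item[$(*)$] Let $b,b'$ have the same $c$. Suppose that for every $i$ and $a'\in I_i(b')\setminus I_i(b)$, there is $a\in I_i(b)$ with $\mu_{ia}<\mu_{ia'}$. Then $F_{\mu,b}\subseteq F_{\mu,b'}$, and the inclusion multiplies norms by $e^{\mu\cdot(u'-u)}$.
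\end{itemize}
The hypothesis holds if, for some $t>0$, each $I_i(b)$ is the set that minimises $u'_{ia}-h_{ia}(c)+t\mu_{ia}$. Indeed, an index $a'$ can drop out of the minimising set only by being overtaken by an index of smaller slope.

\paragraph{Varying $c$} Let $\Gamma$ index the variables $w_l$ and $z_{ij}$, including $j=0$. Write monomials on $Z$ homogeneously, as $z^n$ with $n\in\Z^\Gamma$ and $\sum_jn_{ij}=0$ for each $i$. Then $c$-space is a quotient of $\R^\Gamma$. Put
\[ D_\nu z^n=n_\nu z^n,\qquad S(n)=\{\nu\in\Gamma\ :\ n_\nu>0\}. \]
Say that $n$ has \emph{sign} $S\subseteq\Gamma$ if $n_\nu\ge0$ on $S$ and $n_\nu\le0$ off $S$. A given $n$ may have several signs.

\begin{lemma}\label{SIGNS}
Let $\sigma$ be a continuous section of $N$ over part of $c$-space. Suppose that $\mu\cdot u$ and the sets $I_i$ are constant along $\sigma$, and that $\mu_{ia}=0$ for $a\in I_i$. Then $\sigma^{-1}F_\mu$ is an orthogonal sum of sheaves $E_S$, $S\subseteq\Gamma$, of the following form. A germ of $E_S$ at $c$ is a tuple of elements of $R_c$, subject to linear equations independent of $c$. All its exponents have sign $S$, and are non-zero if $\mu=0$. Its norm is a fixed multiple of the largest norm of an entry.
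\end{lemma}
\begin{proof}
For $\sh O'$, sort the monomials of $\eta$ according to $S(n)$.

For $\lie g$, take the torus co-ordinates that omit some $a_i\in I_i$, and write $\eta_{ia}$ for $\eta_{x_{ia}}$. By \eqref{REGULAR}, the $\eta_y$ for these co-ordinates lie in $R_c$. The equations of $Y$ determine the remaining ones:
\[ \eta_{ia_i}=\beta_i-\sum_{a\ne a_i}\eta_{ia},\qquad \beta_i=f_i^{-1}\sum_j\eta_{z_{ij}}z_{ij}, \]
where $\eta_{z_{i0}}=0$. Condition \eqref{REGULAR} for $\eta_{ia_i}$ is automatic if $|I_i|=1$, and says that $\beta_i\in R_c$ if $|I_i|\ge2$.

Define $\zeta_\nu\in R_c$ for $\nu\in\Gamma$ as follows. If $\nu=(i,j)$ with $|I_i|\ge2$, put $\zeta_\nu=\eta_{z_{ij}}-\beta_i$. Otherwise let $\zeta_\nu$ be the $\eta$ of the variable indexed by $\nu$. Since $|\beta_i|_c\le\max_j|\eta_{z_{ij}}|_c$, this change preserves the norm. Germs of $\lie g_\mu$ now correspond to tuples $(\eta_{ia})_{a\ne a_i},(\zeta_\nu)$ in $R_c$ that satisfy
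\begin{gather}
\zeta_{i0}=0\ \text{ if }|I_i|=1,\qquad \sum_j\zeta_{ij}z_{ij}=0\ \text{ if }|I_i|\ge2,\label{TANGENT}\\
x^{-\mu}\divg\xi=\sum_{i,\,a\ne a_i}\mu_{ia}\eta_{ia}+\sum_\nu D_\nu\zeta_\nu=0,\label{DIV}
\end{gather}
and that have no constant terms if $\mu=0$. For this last point, note that when $\mu=0$ we have $\beta_i=\xi f_i/f_i$, which has no constant term by the definition of $\lie g$.

Assign a term $z^n$ of $\zeta_\nu$ to the set $S(n+e_\nu)$ if $\nu=(i,j)$ with $|I_i|\ge2$. Assign every other term $z^n$ to $S(n)$. In both cases the assigned set is a sign of $n$. The second equation of \eqref{TANGENT} relates only terms with the same $n+e_\nu$. Equation \eqref{DIV} relates only terms with the same $n$, and a term of $\zeta_\nu$ contributes to it only if $n_\nu\ne0$, in which case $S(n+e_\nu)=S(n)$. So the equations decouple according to the assigned set.
\end{proof}

\begin{proof}[Proof of proposition \ref{NONCRIT}]
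\emph{Non-zero weights.} Let $\bar\mu$ be the orthogonal projection of $\mu\ne0$ to the space $\{\sum_av_{ia}=0\text{ for all }i\}$. Its length is at least $1/\sqrt2$. Put $v=-\bar\mu/|\bar\mu|^2$, so that $\mu\cdot v=-1$ and $|v|\le\sqrt2$. The lines $t\mapsto(u+tv,c)$ fibre $N$, and $F_\mu$ decays along them by $(*)$. Apply lemma \ref{LINE}.

\emph{Weight zero.} Map $N$ to the vectors $(u_{ia}-h_{ia}(c))_a$ modulo constants. The fibres are the images of uniformly Lipschitz sections $\sigma$, to which lemma \ref{SIGNS} applies. Let $v_S$ be the image in $c$-space of the vector that is $-1$ on $S$ and $1$ off $S$. In this direction, $\log|z^n|$ has slope $-\sum|n_\nu|\le-1$ for each non-zero $n$ of sign $S$. So $E_S$ decays along the lines in the direction $v_S$, and $E_S=0$ if $v_S=0$. Lemma \ref{LINE} applies again, and the first statement follows.

\emph{The neighbourhoods.} Let $(u^0,c^0)$ be central, let $Q$ be the image in $c$-space of the cube $[-1,1]^\Gamma$, and put
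\[ C=\{(u,c)\in N\ :\ u_{ia}\le u^0_{ia}+\delta,\quad c\in c^0+\delta'Q\},\qquad0<\delta'\ll\delta. \]
Each fibre $C_c$ is a product of simplices. Call an index \emph{capped} at a point if $u_{ia}=u^0_{ia}+\delta$. The average over $a$ of $u_{ia}-u^0_{ia}$ and the variation of the $h_{ia}$ are $O(\delta')$. Hence a capped index never lies in $I_i$.

Fix $\mu$, and let $A_i=\{a:\mu_{ia}=0\}$. Let $\sigma(c)\in C_c$ be the point at which the indices outside $A_i$ are capped and $u_{ia}-h_{ia}(c)$ is independent of $a\in A_i$. Along $\sigma$, we have $I_i=A_i$ and $\mu\cdot u$ is constant.

\emph{Contracting the fibres.} First move $u\in C_c$ along the path $u(t)$, $t\ge0$, of nearest points of $C_c$ to $u+t\mu$. It has the form
\[ u_{ia}(t)=\min(u^0_{ia}+\delta,\ u_{ia}+t\mu_{ia}-\lambda_i(t)). \]
Since capped indices are not in $I_i$, the set $I_i(u(t))$ is the one that minimises $u_{ia}-h_{ia}(c)+t\mu_{ia}$. Also $\mu\cdot u(t)\ge\mu\cdot u$, because projection to a convex set is monotone. Once $t$ exceeds a bound independent of $u$, all indices outside $A_i$ are capped: otherwise the co-ordinates indexed by $A_i$ would be unbounded below.

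Then move in a straight line to $\sigma(c)$. On this segment $\mu\cdot u$ is constant, and $I_i\subseteq A_i$ is constant until the endpoint, where it becomes $A_i$. By $(*)$, the whole contraction satisfies the hypothesis of lemma \ref{HOMOTOPY} for $F_\mu^r$. By proper base change,
\[ H^*(C,F^r_\mu)=H^*(c^0+\delta'Q,\sigma^{-1}F_\mu^r)=\bigoplus_SH^*(c^0+\delta'Q,E_S^r). \]

\emph{Contracting the base.} Every monomial of sign $S$ attains its maximum on $c^0+\delta'Q$ at the point $c^0-\delta'v_S$. So the linear contraction to this point satisfies the hypothesis of lemma \ref{HOMOTOPY} for $E_S^r$. This proves the second statement.
\end{proof}

\begin{cor}\label{GOOD}
The sheaves of groups $\sh U=(1+\sh O^0)/(1+\lie m)$ and $G$ are non-critical on $N$. Every point has arbitrarily small compact neighbourhoods $C$ with $H^1(C,G^r/G^{2r})=0$ for all $r>0$.
\end{cor}
\begin{proof}
These sheaves, like $\sh O'$ and $\lie g$, depend only on $\pi$ and $\pm\Omega$. So for local statements we may assume, by lemma \ref{CENTRE}, that the point is central. The second claim then follows from $G^r/G^{2r}\cong\bigoplus\lie g_\mu^r/\lie g_\mu^{2r}$.

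Next, $F$ is complete. A section of $F/F^r=\bigoplus F_\mu/F_\mu^r$ over $C$ has finitely many non-zero components, and each lifts to $F_\mu(C)$ because $H^1(C,F_\mu^r)=0$. Lifts of a compatible sequence form a uniformly Cauchy sequence, which converges over the interior of $C$ to a section of $F$.

The maps $e$ are $\exp$ for $G$, and $g\mapsto1+g$ for $\sh U$ as in proposition \ref{VANISH}.
\end{proof}

\section{From singular affine manifolds to rigid spaces}

\begin{defns}\label{DEF_SING}
A \emph{torus fibration with standard singularities} is a continuous map $X\to B$ from an analytic space that is, locally on $B$, isomorphic to the map $\pi$ of a standard model. A \emph{volume element} on it is a top form, defined up to a local sign, that is locally the form $\pm\Omega$ of some such chart.

A \emph{$k$-affine manifold with standard singularities} is a space $B$ with a closed subset $\Delta$ and a boundaryless $k$-affine structure on $B\setminus\Delta$, locally isomorphic to the base of a standard model.
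\end{defns}

\subsection{Volume elements}

The charts of a fibration are not required to preserve $\pm\Omega$. To show that they can be made to, we use a version of Moser's argument.

\begin{lemma}\label{MOSER}
In a standard model, let $g$ be a section of $(\sh O')^0$. Locally there is an automorphism $\alpha$ over $N$ with $\alpha^*((1+g)\Omega)=\Omega$.
\end{lemma}
\begin{proof}
Work on the interior of a small neighbourhood $C$ of a central point, as above, with the supremum norm $\|\cdot\|$. We may assume $\|g\|<1$. We first solve $\divg\xi=g$ with $\|\xi\|\le\|g\|$.

For a component $g_\mu$ with $\mu\ne0$, take $g_\mu\theta/\mu(\theta)$, where $\theta$ is the field of a cocharacter of $T$ with $\mu(\theta)\ne0$.

The component $g_0$ is a Laurent series without constant term. It is enough to write each $z^n$, $n\ne0$, as the divergence of a field of weight zero whose norm over every box $c^0+\rho Q$ is at most that of $z^n$. If some $w_l$ has exponent $n_l\ne0$, take $n_l^{-1}z^nw_l\partial_{w_l}$. Otherwise the norm of $z^n$ on the box is $\exp(\rho\sum|n_\nu|)$. Choose $i,j,j'$ with $n_{ij}<0<n_{ij'}$, and put $n'=n+e_{ij}-e_{ij'}$. The tuple with $\zeta_{ij}=z^n$, $\zeta_{ij'}=-z^{n'}$ and all other entries zero satisfies \eqref{TANGENT}, so it defines a regular field. Its divergence is
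\[ n_{ij}z^n-n'_{ij'}z^{n'}. \]
Here $\sum|n'_\nu|=\sum|n_\nu|-2$, and the second term vanishes if $n'=0$. We conclude by induction.

Now $\exp(-\xi)$ pulls $(1+g)\Omega$ back to $(1+g')\Omega$ with $\|g'\|\le\|g\|^2$, and $\langle g'\rangle=0$ by invariance of $\Res$. On iterating, the composites converge uniformly to $\alpha$.
\end{proof}

\begin{prop}\label{VOLUME}
A torus fibration with standard singularities over a compact base has a unique volume element.
\end{prop}
\begin{proof}
Off $\Delta$, the ratio of the forms of two charts is the logarithmic Jacobian of a change of toric chart. By lemma \ref{UNITS}, it lies in $\pm(1+\sh O^0)$. As $\Delta$ does not locally disconnect the base, lemma \ref{MAX} gives the same conclusion on $\Delta$. So the forms $\pm(1+g)\Omega$ with $g\in\sh O^0$, taken modulo $1+\lie m$, make up a globally defined $\sh U$-torsor.

Each local section of the torsor has a unique representative with $\Res=\pm1$, that is, with $\langle g\rangle=0$. By lemma \ref{MOSER}, these representatives are exactly the local volume elements. The torsor has a unique global section by corollary \ref{GOOD}, aside \ref{METRIC} and proposition \ref{TORSOR}.
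\end{proof}

\subsection{Existence and uniqueness of lifts}

The volume element gives the base the structure of a $k$-affine manifold with standard singularities. By its uniqueness, this construction is functorial for isomorphisms of fibrations.

\begin{thm}\label{SING}
Let $k$ have residue characteristic zero. Passage to the base is an equivalence from the groupoid of torus fibrations with standard singularities over compact bases to the groupoid of compact $k$-affine manifolds with standard singularities.
\end{thm}
\begin{proof}
Let $B$ be a compact $k$-affine manifold with standard singularities. For open $V\subseteq B$, let $\sh X(V)$ be the groupoid of fibrations over $V$ with standard singularities and discriminant $\Delta\cap V$, equipped with a volume element and an identification of the induced $k$-affine structure with that of $V$.

Analytic spaces glue along open sets, so $\sh X$ is a stack. It has local objects by definition, and any two are locally isomorphic by proposition \ref{LIFT}. The same proposition shows that the changes of chart of $B$ are locally bi-Lipschitz, so aside \ref{METRIC} provides a metric. The automorphism sheaves are the sheaves $G$ of lemma \ref{AUT}. Their norms are operator norms for the supremum on fibres, and so are respected by isomorphisms.

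By corollary \ref{GOOD} and proposition \ref{GERBE}, $\sh X$ has a global object, unique up to unique isomorphism. By proposition \ref{VOLUME}, the volume element of a global object is the canonical one. Hence $\sh X(B)$ is the fibre over $B$ of the functor in the statement, and the functor is an equivalence.
\end{proof}

\begin{cor}\label{LINES}
Up to isomorphism over its base, the analytic K3 surface with volume element constructed in \cite[part 3]{KS} depends only on the $k$-affine structure, and not on the collection of lines.
\end{cor}
\begin{proof}
That surface is glued, by maps preserving the volume form, from toric charts and from the model $(xy-1)z=1$ of \cite[\S8]{KS}. After inverting $z$, the latter is our standard model with $s=p_1=q_1=1$, $d=0$ and $h=0$. The induced $k$-affine structure is the prescribed one for every choice of lines. So each choice gives a global object of the same gerbe $\sh X$.
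\end{proof}

\end{document}
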